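# Ginzburg–Landau field theory as a limit of an attractive Fermi gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the two-dimensional Ginzburg–Landau field theory, that is, the complex $\phi^4_2$ measure, from the Gibbs state of spin-$\frac12$ fermions with an attractive pairing interaction. The Fermi energy $\mu$ tends to infinity at fixed coupling. All equal-time correlation functions of the Cooper pair field converge, in a temperature window of width $1/\mu$. The window lies below the BCS critical temperature by an explicit multiple of $\mu^{-1}\log\mu$, and this displacement supplies the divergent mass counterterm. No quasi-free or static approximation is made. The proof adapts the functional integral method by which Fröhlich, Knowles, Schlein and Sohinger obtained $\phi^4_2$ from a repulsive Bose gas. Their sign condition on the effective action fails for attractive forces. We replace it with a determinant inequality that is exact to second order, combined with Gaussian isoperimetry.

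## 1. Introduction

### 1.1. Overview of Ginzburg–Landau theory

Near its critical temperature, a superconductor is described by a complex field $\phi$ and the functional

$$S(\phi)=\int\Big(|\nabla\phi|^2+\theta|\phi|^2+\frac\lambda2|\phi|^4\Big).$$

The functional is used in two ways. Away from the transition one minimizes it. In a narrow window around the transition fluctuations dominate, and one uses the formal measure $e^{-S(\phi)}D\phi$ instead; see [17]. In two dimensions this is the complex $\phi^4_2$ measure, whose construction goes back to Nelson [24] and requires an infinite renormalization of $\theta$.

Gor'kov [12] computed the coefficients of $S$ formally from the theory of Bardeen, Cooper and Schrieffer (BCS) [1]. Frank, Hainzl, Seiringer and Solovej [9] proved that the minimization problem for $S$ arises from that for the BCS functional; see [7] for an extension to general external fields. The BCS functional is itself an approximation, obtained by restricting to quasi-free states, and its derivation from many-body quantum mechanics remains heuristic [14]. In particular, these results say nothing about the measure $e^{-S}$.

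On the many-body side, mean-field theory is exact for the *reduced* BCS Hamiltonian, in which only pairs of total momentum zero interact [2, 13, 21, 4]. The order parameter of that model is a single complex number, so no gradient term can appear. For pairs of arbitrary momentum, Feldman, Magnen, Rivasseau and Trubowitz [8] identified an intrinsic large parameter, the number of sectors of the Fermi surface. Lehmann [18] used Hadamard's inequality to locate the global minimum of the effective potential. We know of no derivation of the Ginzburg–Landau measure from a many-fermion Hamiltonian.

For bosons much more is known. Nonlocal field theories were derived in [19, 10], and the local $\phi^4_2$ theory by Fröhlich, Knowles, Schlein and Sohinger [11]. Later work treats $\phi^4_3$ [23, 20], inhomogeneous gases [6] and $P(\phi)_2$ [22]. In all of these the limiting field is the field of the particles themselves. The real $\phi^4_2$ measure is also a limit of the Ising–Kac model [15].

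### 1.2. The Ginzburg–Landau measure as a limit of a Fermi gas

We consider electrons in two dimensions that attract each other in a Debye shell around the Fermi surface. Pairs interact if their total momentum is at most a fixed, arbitrarily large multiple of the inverse coherence length. As the Fermi energy $\mu$ grows, the coherence length is of order $\sqrt\mu$, and we work on a torus of side of order $\mu$. We prove that the pair field converges to the complex $\phi^4_2$ field. Every value of $\lambda>0$ and of the renormalized mass is attained.

The strategy is that of [11]. One writes the Gibbs state as a Gaussian integral over an auxiliary space-time field, with a complex integrand. A deterministic bound controls the modulus of the integrand, and a quantitative saddle point analysis compares it with a regularized classical theory. Nelson's argument then removes the regularization. Observables are moved onto the auxiliary field by Gaussian integration by parts.

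In [11] the auxiliary field is an imaginary potential, and the effective action has a real part of favourable sign. Here the integrand is a fermionic determinant that grows with the field. At criticality it exactly cancels the Gaussian weight of the constant mode to second order. Moreover, the integral has about $\mu$ relevant degrees of freedom. A bound that misses the quadratic part of the action by a constant factor therefore loses $e^{c\mu}$. This is as large as the cost of a field of order one on a coherence area, so such a bound cannot exclude large fields.

Our main new tool, Lemma 5.3, is a global upper bound on the determinant whose quadratic part is exact. With Gaussian isoperimetry it reduces the loss to the exponential of a power of $\log\mu$. No cluster expansion is needed.

### 1.3. Outlook

We do not treat the following questions.

1. Removing the restriction on the pair momentum brings in the forward and exchange channels at leading order. This seems to require a renormalization group analysis.
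2. In three dimensions one expects the complex $\phi^4_3$ measure.
3. An external vector potential $A$ should replace $\nabla$ by $\nabla+2iA$, as in [9].
4. Our limit has finite macroscopic volume, so it makes no assertion about a phase transition.

## 2. Setup and results

### 2.1. Classical field theory

Let $(\xi_n)_{n\in\mathbb Z^2}$ be independent standard complex Gaussians. On the unit torus define

$$\phi_N(x)=\sum_{|n|\le N}\frac{\xi_n\,e^{2\pi in\cdot x}}{(1+4\pi^2|n|^2)^{1/2}},\qquad c_N=\mathbb E|\phi_N(x)|^2,$$

and let $\phi$ be the limit as $N\to\infty$. For a trigonometric polynomial $f$ put $\phi(f)=\int\bar f\phi$. For $\lambda>0$ and $\theta\in\mathbb R$ set

$$V_{N,\theta}=\frac\lambda2\int{:}|\phi_N|^4{:}+\theta\int{:}|\phi_N|^2{:},$$

where ${:}|\phi_N|^2{:}=|\phi_N|^2-c_N$ and ${:}|\phi_N|^4{:}=|\phi_N|^4-4c_N|\phi_N|^2+2c_N^2$. Then $V_{N,\theta}$ has an $L^2$ limit $V_\theta$, and $e^{-V_\theta}$ is integrable (see Section 4). The complex $\phi^4_2$ theory is the expectation

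$$\mathbb E_{\lambda,\theta}[\,\cdot\,]=\mathbb E[\,\cdot\;e^{-V_\theta}]/\mathbb E[e^{-V_\theta}].$$

### 2.2. Quantum many-body system

Fix $g,\kappa,\ell>0$ and a real even function $w\in C_c^\infty(\mathbb R)$ with $w(0)=1$. Let $\Lambda$ be the two-dimensional torus of side $L=\ell\mu$. For $k\in\frac{2\pi}L\mathbb Z^2$ and $\sigma\in\{\uparrow,\downarrow\}$, let $c_{k\sigma}$ be fermionic annihilation operators, and put $\varepsilon_k=|k|^2-\mu$. Define

$$\psi_\sigma(x)=\frac1L\sum_kw(\varepsilon_k)e^{ik\cdot x}c_{k\sigma},\qquad B(x)=\psi_\downarrow(x)\psi_\uparrow(x),\qquad B_q=\frac1L\int_\Lambda e^{-iq\cdot x}B(x)\,dx.$$

The Hamiltonian is

$$H=H_0-\frac g2\sum_{|q|\le\kappa/\sqrt\mu}\big(B_q^*B_q+B_qB_q^*\big),\qquad H_0=\sum_{k,\sigma}\varepsilon_kc_{k\sigma}^*c_{k\sigma}.$$

The term $q=0$ is the reduced BCS interaction. The symmetric ordering differs from normal ordering by a constant and a one-body energy of size $O(1/\mu)$. We write $\langle O\rangle_\mu=\operatorname{Tr}(Oe^{-\beta H})/\operatorname{Tr}e^{-\beta H}$, where $\beta=1/T$.

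The function

$$\mathcal X(\beta)=\frac1{4\pi}\int w(\varepsilon)^4\,\frac{\tanh(\beta\varepsilon/2)}{2\varepsilon}\,d\varepsilon$$

increases strictly from $0$ to $\infty$. The BCS critical temperature $T_c=1/\beta_c$ is defined by $g\mathcal X(\beta_c)=1$. With $\mathsf G(\varepsilon,\omega)=w(\varepsilon)^2/(\varepsilon+i\omega)$ and sums over $\omega\in\pi T_c(2\mathbb Z+1)$, set

$$a=\frac{T_c}{4\pi}\sum_\omega\int|\partial_\varepsilon\mathsf G|^2d\varepsilon,\qquad b=\frac{T_c}{4\pi}\sum_\omega\int|\mathsf G|^4d\varepsilon,\qquad d=\beta_c\mathcal X'(\beta_c).$$

These constants are positive. The rescaled pair field is

$$\Phi(f)=\frac{g\sqrt{\beta a\mu}}{L^2}\int_\Lambda\bar f(x/L)\,B(x)\,dx.$$

### 2.3. Results

**Theorem 2.1.** *There is a constant $\theta_0=\theta_0(g,w,\kappa,\ell)$ with the following property. Fix $t\in\mathbb R$ and let*

$$T=T_c\Big(1-\frac{\alpha\log\mu-t}{\mu}\Big),\qquad\alpha=\frac{bT_c}{2\pi ad}.\tag{2.1}$$

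*Put $\lambda=\ell^2bT_c/a^2$ and $\theta=\theta_0+\ell^2d\,t/a$. Let $f_1,\dots,f_r$ be trigonometric polynomials. For each $m$, let $(O_m,o_m)$ be either $(\Phi(f_m),\phi(f_m))$ or $(\Phi(f_m)^*,\overline{\phi(f_m)})$. Then*

$$\lim_{\mu\to\infty}\langle O_1\cdots O_r\rangle_\mu=\mathbb E_{\lambda,\theta}[o_1\cdots o_r].$$

The limiting field has finite exponential moments, so the method of moments gives the following.

**Corollary 2.2.** *The distribution of $\Phi(f)+\Phi(f)^*$ in the Gibbs state converges to that of $2\operatorname{Re}\phi(f)$ under $\mathbb E_{\lambda,\theta}$.*

**Remark 2.3.** The constants $a,b,d,\alpha,\lambda$ do not depend on $\kappa$. Let the Debye shell widen at fixed $T_c$, so that $w(\varepsilon)$ becomes $w(\varepsilon/\omega_D)$ with $\omega_D\to\infty$. Then $a$ and $b$ tend to Gor'kov's value $7\zeta(3)/(32\pi^3T_c^2)$, and $d\to1/(4\pi)$. The relative displacement in (2.1) becomes $2(T_c/\mu)\log\mu$. This is the logarithmic fluctuation shift predicted for two-dimensional superconductors [17]. It is much larger than the width of the window.

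## 3. Structure of the proof

From now on $\mu$ is large and (2.1) holds. Constants may depend on $g,w,\kappa,\ell,t$ and on the $f_m$. We write $x\lesssim y$ for $x\le Cy$, and $x\prec y$ for $x\le C(\log\mu)^Cy$. For matrices, $\|\cdot\|_j$ is the Schatten norm. We put $\langle n\rangle=1+|n|$.

A random variable $X$ is *negligible* if $\mathbb P(|X|>\mu^{-c})\le e^{-\mu^c}$ for some $c>0$. By (A1) in Appendix A, a Gaussian polynomial of bounded degree with $\mathbb E|X|\lesssim\mu^{-c}$ is negligible.

**Step 1** compares the Fermi gas with the classical theory at cutoff $N=\mu^{1/10}$. **Step 2** removes the cutoff. Theorem 2.1 follows from the two resulting propositions.

**Proposition 3.1.** *Let $N=\mu^{1/10}$. There are real numbers $\theta_\mu\to\theta$ such that*

$$\langle O_1\cdots O_r\rangle_\mu-\frac{\mathbb E[o_1\cdots o_r\,e^{-V_{N,\theta_\mu}}]}{\mathbb E[e^{-V_{N,\theta_\mu}}]}\to0.$$

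**Proposition 3.2.** *If $N\to\infty$ and $\theta_N\to\theta$, then $e^{-V_{N,\theta_N}}\to e^{-V_\theta}$ in $L^\gamma$ for every $\gamma<\infty$.*

## 4. Proof of Proposition 3.2

This is Nelson's argument [24]; see also [11, Section 4.2]. Young's inequality with exponents $2,\frac65,\frac65,\frac65$ gives

$$\sum_{n_1+n_3=n_2+n_4}\langle n_1\rangle^{-3/2}\langle n_2\rangle^{-2}\langle n_3\rangle^{-2}\langle n_4\rangle^{-2}<\infty.\tag{4.1}$$

Let $\theta$ range over a bounded set. For $|n|>N$ we have $\langle n\rangle^{-2}\le N^{-1/2}\langle n\rangle^{-3/2}$. Wick's theorem and (4.1) therefore give $\|V_{N',\theta}-V_{N,\theta}\|_{L^2}\lesssim N^{-1/4}$ for $N'\ge N\ge2$. Completing the square gives $V_{N,\theta}\ge-C\log^2N$. Hence, by (A1), for all $N,N'\ge2$,

$$\mathbb P\big(V_{N',\theta}<-C\log^2N-1\big)\lesssim\exp(-cN^{1/8}).$$

Thus $\mathbb P(V_{N',\theta}<-u)\lesssim\exp(-ce^{c\sqrt u})$, uniformly in $N'$. The variables $e^{-V_{N,\theta_N}}$ are bounded in every $L^\gamma$ and converge in probability. $\square$

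## 5. Proof of Proposition 3.1

### 5.1. The functional integral

Put $M=\lceil\exp(\log^2\mu)\rceil$, $\delta=\beta/M$ and $\Omega=\beta L^2$. Then $\delta$ is smaller than any power of $1/\mu$, while $\log M\prec1$. Space-time is $\{\delta,2\delta,\dots,\beta\}\times\Lambda$, with measure $\delta\sum_\tau\int dx$. Frequencies are taken modulo $2\pi/\delta$, and $\langle\omega\rangle=1+\operatorname{dist}(\omega,2\pi\mathbb Z/\delta)$.

The letter $p=(\omega,q)$ denotes a momentum with $\omega\in\frac{2\pi}\beta\mathbb Z$, and $K=(\omega,k)$ one with $\omega\in\frac{2\pi}\beta(\mathbb Z+\frac12)$. The functions $e_p=\Omega^{-1/2}e^{i(q\cdot x-\omega\tau)}$, and likewise $e_K$, are orthonormal bases of the periodic and antiperiodic functions. We always write

$$q=2\pi n/L=y/\sqrt\mu,\qquad\mathcal P=\{p:|y|\le\kappa\}.$$

Let $G$ be the finite-rank Fourier multiplier

$$G(K)=G_\delta(\varepsilon_k,\omega),\qquad G_\delta(\varepsilon,\omega)=w(\varepsilon)^2\,\frac\delta2\coth\frac{\delta(\varepsilon+i\omega)}2.$$

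It satisfies $|G(K)|\lesssim\langle\omega\rangle^{-1}$ and vanishes except for $O(L^2)$ values of $k$. For space-time functions $\Delta^\pm$, acting by multiplication, define

$$D(\Delta^+,\Delta^-)=\det(1+G\Delta^+\bar G\Delta^-).$$

Let $z\in\mathbb C^r$ with all $|z_m|\le1$. All estimates below are uniform in $z$. Define sources $J^\pm$ at the times $m\delta$, $1\le m\le r$, by

$$J^+(m\delta,x)=\frac{z_mg\sqrt{\beta a\mu}}{\delta L^2}f_m(x/L)\ \text{ if }O_m=\Phi(f_m)^*,\qquad J^-(m\delta,x)=\frac{z_mg\sqrt{\beta a\mu}}{\delta L^2}\bar f_m(x/L)\ \text{ if }O_m=\Phi(f_m).$$

They vanish in all other cases. Let $\Delta=\sum_{p\in\mathcal P}\Delta_pe_p$. Let $\mathbb E_g$ be the expectation under which the $\Delta_p$ are independent centred complex Gaussians of variance $g$. Set

$$\mathcal Z(z)=\mathbb E_g\,D(\Delta+J^+,\bar\Delta+J^-).$$

**Lemma 5.1.** $\langle O_1\cdots O_r\rangle_\mu=\partial_{z_1}\cdots\partial_{z_r}\mathcal Z(0)/\mathcal Z(0)+o(1)$.

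*Proof.* Modes with $w(\varepsilon_k)=0$ decouple, and we discard them. The one-particle space then has dimension $n_0\lesssim\mu^2$, and $\|H\|,\|O_m\|\le\mu^C$. Use $c_{k\uparrow}$ and $c_{-k\downarrow}^*$ as annihilation operators, and write $d\Gamma$ and $\Gamma$ for additive and multiplicative second quantization. Then $H_0=d\Gamma(h)+\text{const}$ with $h=\operatorname{diag}(\varepsilon,-\varepsilon)$, and

$$\int(\Delta^+B^*+\Delta^-B)\,dx=d\Gamma(v),\qquad v=\begin{pmatrix}0&w\Delta^+w\\w\Delta^-w&0\end{pmatrix},$$

where $w$ stands for the multiplier $w(\varepsilon_k)$. Define

$$W(v)=\det(1-v/2)\;\Gamma\big((1-v/2)^{-1}(1+v/2)\big).$$

By Cramer's rule, $W$ is a polynomial in $v$ of degree at most $n_0$. It is bounded by a constant for $\|v\|\le1/n_0$. Its homogeneous parts therefore satisfy

$$\|W_j(v)\|\le C(n_0\|v\|)^j.\tag{5.1}$$

For traceless $v$ we have $W_1=d\Gamma(v)$ and $W_2=\frac12d\Gamma(v)^2-\frac18\operatorname{tr}v^2$.

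Let $v_m$ be the matrix $v$ at time $m\delta$, and put $\mathbf v=\bigoplus_mv_m$. Let $S$ be the antiperiodic shift by $\delta$, and put $\mathbf S=e^{-\delta h}S$. Recall that $\operatorname{Tr}\Gamma(t)=\det(1+t)$ and $\det(1+t_1\cdots t_M)=\det(1-(\bigoplus t_m)S)$. These identities give

$$\frac{\operatorname{Tr}\prod_{m=1}^MW(\delta v_m)e^{-\delta H_0}}{\operatorname{Tr}e^{-\beta H_0}}=\det\Big(1-\frac\delta2\mathbf v\,\frac{1+\mathbf S}{1-\mathbf S}\Big)=D(\Delta^+,\Delta^-).\tag{5.2}$$

In the last step we used $\mathbf S=e^{-\delta(h+i\omega)}$ in the basis $e_K$, and took a Schur complement.

Under $\mathbb E_g$ the time slices are independent. In a slice without source,

$$\mathbb E_g\,d\Gamma(v)^2=-\tfrac2\delta(H-H_0),\qquad(\mathbb E_g\|\delta v\|^j)^{1/j}\le\mu^C\sqrt{j\delta}.$$

Hence (5.1) gives

$$\mathbb E_g[W(\delta v)]\,e^{-\delta H_0}=e^{-\delta e_0}\big(1+O(\mu^C\delta^{3/2})\big)e^{-\delta H},$$

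with the scalar $e_0=\frac\delta8\mathbb E_g\operatorname{tr}v^2=O(\mu^C)$. In slice $m\le r$, differentiate in $z_m$ at $0$. By (5.1) and Cauchy's estimate, the bracket is then replaced by $O_m+O(\mu^C\sqrt\delta)$.

Insert these expressions into the expectation of (5.2), and remove the errors one at a time by Hölder's inequality with $M$ factors $e^{-\delta H}$. The total error, relative to $e^{-\beta e_0}\operatorname{Tr}e^{-\beta H}$, is $O(\mu^C\sqrt\delta)$. Moving the $O_m$ next to each other costs $O(\mu^C\delta)$. The factor $e^{-\beta e_0}$ cancels in the quotient. $\square$

### 5.2. The Gaussian reference measure

For $p\in\mathcal P$ put $[p]=\mathbf 1_{\omega\ne0}+|y|^2$, and define

$$\chi(p)=\frac1\Omega\sum_KG(K)\bar G(K-p),\qquad\chi^\sharp(p)=\frac1\Omega\sum_K|G(K)||G(K-p)|,$$

$$R(p)=\frac1\Omega\sum_K|G(K)|^2G(K)\bar G(K-p).$$

Note that $\chi(-p)=\overline{\chi(p)}$. The next lemma is proved in Appendix B.

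**Lemma 5.2.** *The following hold for $p\in\mathcal P$.*

(i) *$\chi^\sharp(p)+\mu|\operatorname{Im}\chi(p)|\lesssim\langle\omega\rangle^{-1}\log(1+\langle\omega\rangle)$. If $\omega=0$, then $\chi(p)$ and $R(p)$ are real.*

(ii) *$[p]\lesssim\chi(0)-\chi^\sharp(p)\le\chi(0)-\operatorname{Re}\chi(p)\lesssim[p]$.*

(iii) *$\chi(0)=\mathcal X(\beta)+O(\mu^{-2})$. Moreover, $\chi(0)-\chi(0,q)=|y|^2(\hat a(y)+O(\mu^{-1}\log\mu))$, where $\hat a$ is a fixed positive Lipschitz function with $\hat a(0)=a$.*

(iv) *$|\operatorname{Re}R(p)|\lesssim\langle\omega\rangle^{-2}$. For each fixed $l\in\mathbb Z$ and $\omega=2\pi l/\beta$, the quantities $\chi(p)$ and $R(p)$ equal fixed Lipschitz functions $\hat\chi_l(y)$ and $\hat R_l(y)$ up to $O(\mu^{-1}\log\mu)$. Also $\hat R_0(0)=b$.*

Put $\eta=a/(\ell^2\mu)$, so that $a|y|^2=4\pi^2\eta|n|^2$ and $\eta\Omega=\beta a\mu$. By (2.1) and (iii),

$$m_\mu:=1+\frac{\chi(0)-1/g}\eta=1+\frac\lambda{2\pi}\log\mu-\frac{\ell^2d}at+o(1).\tag{5.3}$$

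Call $p$ *low* if $\omega=0$ and $|n|\le N$, and let $\mathcal L$ be the set of low momenta. Define

$$s(p)=\frac1g-\operatorname{Re}\chi(p),\qquad s_*(p)=\begin{cases}\eta(1+4\pi^2|n|^2),&p\in\mathcal L,\\s(p),&p\notin\mathcal L,\end{cases}\qquad\mathcal C(p)=\frac1{s_*(p)}.$$

For $p\notin\mathcal L$ we have $[p]\gtrsim N^2/\mu$, which is much larger than $|\chi(0)-1/g|$. By (ii), both $s(p)$ and $1/g-\chi^\sharp(p)$ are then comparable to $[p]$. For $p\in\mathcal L$, (ii) and (iii) give $\chi^\sharp(p)-\chi(p)\le(a-c)|y|^2$. Hence there is $c_0>0$ such that

$$\chi^\sharp(p)-\operatorname{Re}\chi(p)\le(1-c_0)\,s_*(p)\qquad(p\in\mathcal P).\tag{5.4}$$

We also have $\mathcal C(p)\lesssim1$ for $\omega\ne0$. Since $|n|\lesssim\sqrt\mu$, it follows that

$$\mathcal C(p)\lesssim\mu\langle n\rangle^{-2}\quad(p\in\mathcal P),\qquad\mathcal C(p)\lesssim\mu N^{-1/2}\langle n\rangle^{-3/2}\quad(p\notin\mathcal L).\tag{5.5}$$

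From now on, under $\mathbb E$ the $\Delta_p$ are independent centred complex Gaussians of variance $\mathcal C(p)$. We identify $\sqrt\eta\,\Delta_p$, for $p\in\mathcal L$, with the Fourier coefficients of $\phi_N$. By (iii),

$$\sum_{p\in\mathcal L}(s-s_*)(p)|\Delta_p|^2=\big(-m_\mu+O(\mu^{-1/5})\big)\|\phi_N\|_{L^2}^2.\tag{5.6}$$

Next we move the time-independent part of the sources out of the determinant. For a complex Gaussian $Z$ of variance $g$ and a polynomial $P$, integration by parts gives

$$\mathbb E\,P(Z+u,\bar Z+u')=\mathbb E\big[P(Z,\bar Z)\,e^{(u\bar Z+u'Z-uu')/g}\big]\qquad(u,u'\in\mathbb C).$$

Apply this to the modes with $\omega=0$, and then change the variances from $g$ to $\mathcal C(p)$. We obtain

$$\mathcal Z(z)=\mathcal N\,e^{O(1/\mu)}\,\mathbb E[F_z\mathcal D],\qquad F_z=\exp\sum_mz_mo_m,\tag{5.7}$$

where $\mathcal N>0$ does not depend on $z$, and

$$\mathcal D=D(\Delta+j^+,\bar\Delta+j^-)\exp\Big(-\sum_{p\in\mathcal P}\operatorname{Re}\chi(p)|\Delta_p|^2-\sum_{p\in\mathcal L}(s-s_*)(p)|\Delta_p|^2\Big).$$

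Here $j^+=\sum j_p^+e_p$ and $j^-=\sum j_p^-\bar e_p$ are the parts of $J^\pm$ with $\omega\neq0$. Their coefficients are $O(\mu^{-1/2})$ and vanish except for boundedly many $q$.

Write $G=u|G|$ with $|u|=1$, and put $A(h)=|G|^{1/2}h|G|^{1/2}$ for a function $h$. Then

$$D(\Delta+j^+,\bar\Delta+j^-)=\det(1+X_1X_2),\qquad X_1=uA(\Delta+j^+),\quad X_2=\bar uA(\bar\Delta+j^-).$$

We record three estimates. First, by (i),

$$\|A(j^\pm)\|_2^2=\sum_p\chi^\sharp(p)|j_p^\pm|^2\prec\mu^{-1}.\tag{5.8}$$

Second,

$$\operatorname{tr}X_1X_2=\sum_p\operatorname{Re}\chi(p)|\Delta_p|^2+\mathcal R,\qquad\mathbb E|\mathcal R|^2\prec\mu^{-1},\tag{5.9}$$

where

$$\mathcal R=i\sum_p\operatorname{Im}\chi(p)|\Delta_p|^2+\sum_p\chi(p)\big(j_p^+\bar\Delta_p+j_p^-\Delta_p+j_p^+j_p^-\big).$$

Indeed, the first sum has mean zero by the symmetry $p\mapsto-p$. It involves only $\omega\ne0$ and $O(\mu)$ values of $q$, so by (i) its variance is $O(\mu\cdot\mu^{-2})$. The second sum is also bounded using (i). Note that $\operatorname{Re}\mathcal R$ is Gaussian.

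Third, (5.5) gives

$$\sup_K\frac1\Omega\sum_p\mathcal C(p)|G(K\pm p)|\prec\mu^{-1}.\tag{5.10}$$

Thus $\mathbb EA(\Delta)^*A(\Delta)$ and $\mathbb EA(\Delta)A(\Delta)^*$ are Fourier multipliers of size $\prec\mu^{-1}|G(K)|$. By (A3),

$$\mathbb E\|A(\Delta)\|_4^4\prec1,\qquad\mathbb E\|A(\Delta)\|_6^6\prec\mu^{-1}.\tag{5.11}$$

### 5.3. Integrability of $\mathcal D$

Let $\vartheta(x)=x-\log(1+x)$. This function is convex and increasing on $[0,\infty)$, and comparable to $\min(x,x^2)$.

**Lemma 5.3.** *Let $X_1,X_2$ be square matrices and put $\Theta=\operatorname{tr}\vartheta(X_1^*X_1)+\operatorname{tr}\vartheta(X_2^*X_2)$. For every $\nu>0$ and every decomposition $X_1-X_2^*=Y_1+Y_2$,*

$$\log|\det(1+X_1X_2)|\le\operatorname{Re}\operatorname{tr}X_1X_2-\frac\Theta4+\frac{1+\nu}2\|Y_1\|_2^2+\Big(1+\frac1\nu\Big)^2\|Y_2\|_4^4.$$

*Proof.* Put $Y=X_1-X_2^*$. We have $\det(1+X_1X_2)=\det\mathbf X$, where

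$$\mathbf X=\begin{pmatrix}1&-X_1\\X_2&1\end{pmatrix},\qquad\mathbf X^*\mathbf X=\begin{pmatrix}1+X_2^*X_2&-Y\\-Y^*&1+X_1^*X_1\end{pmatrix}.$$

Let $Z=(1+X_2^*X_2)^{-1/2}Y(1+X_1^*X_1)^{-1/2}$. Taking a Schur complement shows that $1-Z^*Z\ge0$ and

$$|\det\mathbf X|^2=\det(1+X_1^*X_1)\det(1+X_2^*X_2)\det(1-Z^*Z).$$

The last factor is at most $\exp(-\|Z\|_2^2)$. Also $\|X_1\|_2^2+\|X_2\|_2^2=\|Y\|_2^2+2\operatorname{Re}\operatorname{tr}X_1X_2$. Therefore

$$\log|\det\mathbf X|\le\operatorname{Re}\operatorname{tr}X_1X_2-\frac\Theta2+\frac12\|Y\|_\circ^2,\qquad\|Y\|_\circ^2:=\|Y\|_2^2-\|Z\|_2^2.\tag{5.12}$$

Let $P_i=X_i^*X_i(1+X_i^*X_i)^{-1}$. Use an eigenbasis of $P_2$ for rows and one of $P_1$ for columns, with eigenvalues $\pi_i,\pi_j'\in[0,1)$. Then

$$\|Y\|_\circ^2=\sum_{i,j}\big(1-(1-\pi_i)(1-\pi_j')\big)|Y_{ij}|^2.$$

This formula defines a seminorm on matrices, dominated by $\|\cdot\|_2$. Since $x^2/(1+x)^2\le2\vartheta(x)$, we also have

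$$\|Y_2\|_\circ^2\le\operatorname{tr}P_2Y_2Y_2^*+\operatorname{tr}P_1Y_2^*Y_2\le\big(\|P_1\|_2+\|P_2\|_2\big)\|Y_2\|_4^2\le2\sqrt\Theta\,\|Y_2\|_4^2.$$

Hence

$$\tfrac12\|Y\|_\circ^2\le\tfrac{1+\nu}2\|Y_1\|_2^2+(1+\tfrac1\nu)\sqrt\Theta\,\|Y_2\|_4^2.$$

Insert this into (5.12) and use $xy\le x^2/4+y^2$. $\square$

Discarding $Z$ in this proof gives Fischer's inequality, a block form of the Hadamard inequality used in [18]. Keeping $Z$ is what makes the quadratic part exact.

**Lemma 5.4.** *There is $\gamma>1$ such that $\|\mathcal D\|_{L^\gamma}\le\exp((\log\mu)^C)$.*

*Proof.* We first show that $\Theta$ absorbs the negative mass. Consider the momenta $K=(\pi/\beta,k)$ with $|\varepsilon_k|\le c$. For small fixed $c$ there are at least $c'\mu^2$ of them, and $|G(K+p)|\gtrsim1$ for all $p\in\mathcal L$. Since $j^+$ has no low modes,

$$(X_1^*X_1)_{KK}\ge\frac{|G(K)|}\Omega\sum_{p\in\mathcal L}|G(K+p)||\Delta_p|^2\gtrsim\frac x\mu,\qquad x:=\|\phi_N\|_{L^2}^2.$$

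By convexity of $\vartheta$, we get $\Theta\ge\sum_K\vartheta((X_1^*X_1)_{KK})\gtrsim\min(x^2,\mu x)$. By (5.3) and (5.6),

$$-\sum_{p\in\mathcal L}(s-s_*)(p)|\Delta_p|^2-\frac\Theta4\le Cx\log\mu-c\min(x^2,\mu x)\le C\log^2\mu.\tag{5.13}$$

Next we choose the decomposition in Lemma 5.3. For $h=\sum_{p\in\mathcal P}h_pe_p$ put $Y(h)=uA(h)-A(h)u$ and $\|h\|_*^2=\sum s_*(p)|h_p|^2$. By (5.4),

$$\tfrac12\|Y(h)\|_2^2=\sum_p\big(\chi^\sharp(p)-\operatorname{Re}\chi(p)\big)|h_p|^2\le(1-c_0)\|h\|_*^2.$$

Moreover $X_1-X_2^*=Y(\Delta)+Y'$, where $\|Y'\|_4\le\|Y'\|_2\le1$ by (5.8). By Markov's inequality, the closed set

$$\mathcal A=\big\{h:\|Y(h)\|_4^4\le2\,\mathbb E\|Y(\Delta)\|_4^4\big\}$$

has probability at least $\frac12$. Let $\varrho$ be the $\|\cdot\|_*$-distance from $\Delta$ to $\mathcal A$. Write $\Delta=h+h'$ with $\|h\|_*=\varrho$ and $h'\in\mathcal A$.

Apply Lemma 5.3 with $Y_1=Y(h)$ and $Y_2=Y(h')+Y'$. By (5.11), $\|Y_2\|_4^4\prec1$. Using (5.9) and (5.13), we find

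$$\log|\mathcal D|\le\operatorname{Re}\mathcal R+(1+\nu)(1-c_0)\varrho^2+C_\nu(\log\mu)^C.$$

By (A2), $\mathbb P(\varrho>x)\le e^{-x^2}$. Choose $\nu>0$ and $\gamma>1$ with $\gamma^2(1+\nu)(1-c_0)<1$. The Gaussian variable $\operatorname{Re}\mathcal R$ has bounded mean and variance, so Hölder's inequality concludes the proof. $\square$

### 5.4. Typical fields

Define

$$\theta_\mu=\frac2{\eta\Omega}\sum_{p\in\mathcal P}\mathcal C(p)\operatorname{Re}R(p)-m_\mu.\tag{5.14}$$

**Lemma 5.5.** *There are $c>0$ and constants $E_\mu$, independent of $z$, with $|E_\mu|\prec1$, such that with probability at least $1-e^{-\mu^c}$*

$$\mathcal D=\exp\big(E_\mu-V_{N,\theta_\mu}+O(\mu^{-c})\big).$$

*Proof.* By (5.8) and (5.11), $\|X_1\|_6^6$ and $\|X_2\|_6^6$ are negligible. Hence so is $\|X_1X_2\|_3^3$. When $\|X_1X_2\|_3\le\frac12$ we have

$$\log\det(1+X_1X_2)=\operatorname{tr}X_1X_2-\tfrac12\operatorname{tr}(X_1X_2)^2+O(\|X_1X_2\|_3^3).$$

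By (5.8), (5.11) and Hölder's inequality, removing $j^\pm$ from the second trace is a negligible change. Using (5.6) and (5.9), the exponent of $\mathcal D$ is therefore, up to a negligible term,

$$m_\mu\|\phi_N\|_{L^2}^2-Q,\qquad Q=\tfrac12\operatorname{tr}(G\Delta\bar G\bar\Delta)^2.$$

Decompose $Q=\mathbb EQ+Q_2+Q_4$ into Wick-ordered parts of degrees $0$, $2$ and $4$. By (5.11), $|\mathbb EQ|\prec1$.

*The quartic part.* We have

$$Q_4=\frac1{2\Omega}\sum_{p_1+p_3=p_2+p_4}\Pi(\mathbf p)\,{:}\Delta_{p_1}\bar\Delta_{p_2}\Delta_{p_3}\bar\Delta_{p_4}{:},$$

$$\Pi(\mathbf p)=\frac1\Omega\sum_KG(K)\bar G(K-p_1)G(K-p_1+p_2)\bar G(K-p_4).$$

With $h(\omega)=\langle\omega\rangle^{-1}$,

$$|\Pi(\mathbf p)|\lesssim\sum_\omega h(\omega)h(\omega-\omega_1)h(\omega-\omega_1+\omega_2)h(\omega-\omega_4).$$

The square of the right side, summed over $\omega_1,\omega_2,\omega_4$, equals $\sum_{\omega,\omega'}h(\omega)h(\omega')(h*h)(\omega-\omega')^3$. This is bounded, because $h\in\ell^2$ and $(h*h)^3\in\ell^1$ uniformly in $M$.

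The variance of any part of $Q_4$ is at most $\Omega^{-2}\sum|\Pi|^2\prod_i\mathcal C(p_i)$, summed over the momenta in that part. Since $\Omega^{-2}\lesssim\mu^{-4}$, (5.5) and (4.1) show that the terms with some $p_i\notin\mathcal L$ have total variance $O(N^{-1/2})$.

If all $p_i$ are low, then $\Pi(\mathbf p)=b+O(N\mu^{-1/2})$. Also $b/(\eta^2\Omega)=\lambda+O(\mu^{-1}\log\mu)$. By (4.1) again, $Q_4-\frac\lambda2\int{:}|\phi_N|^4{:}$ is negligible.

*The quadratic part.* Each contraction joins a factor $\Delta$ to a cyclically adjacent factor $\bar\Delta$. Put $\Sigma(K)=\Omega^{-1}\sum_p\mathcal C(p)\bar G(K-p)$, so that $|\Sigma|\prec\mu^{-1}$ by (5.10). Since $\mathcal C(-p)=\mathcal C(p)$, we get $Q_2=\sum_p\rho(p)\,{:}|\Delta_p|^2{:}$ with

$$\rho(p)=\frac1\Omega\sum_K\Big[(G^2\Sigma)(K)\,\bar G(K-p)+\overline{(G^2\Sigma)(K)}\;G(K+p)\Big].$$

Thus $|\rho(p)|\prec\mu^{-1}\langle\omega\rangle^{-1}$, and the terms with $p\notin\mathcal L$ have total variance $\prec N^{-2}+\mu^{-1}$. For $p\in\mathcal L$ we have $|\rho(p)-\rho(0)|\prec\mu^{-1}|y|$. It follows that $Q_2-\eta^{-1}\rho(0)\int{:}|\phi_N|^2{:}$ is negligible.

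Finally, $\rho(0)=2\Omega^{-1}\sum_p\mathcal C(p)\operatorname{Re}R(p)$. The claim follows with $E_\mu=m_\mu c_N-\mathbb EQ$. $\square$

### 5.5. The mass counterterm

**Lemma 5.6.** *$\theta_\mu\to\theta_0+\ell^2d\,t/a$, where $\theta_0$ does not depend on $t$.*

*Proof.* We split the sum in (5.14) into three parts. Recall that $\eta\Omega=\beta a\mu$. The sums $\mu^{-1}\sum_q$ are Riemann sums for $\frac{\ell^2}{4\pi^2}\int_{|y|\le\kappa}dy$.

For $\omega\ne0$ we have $s(p)\gtrsim1$. By Lemma 5.2 (iv) and dominated convergence, these terms converge to

$$\frac{\ell^2T_c}{2\pi^2a}\sum_{l\ne0}\int_{|y|\le\kappa}\frac{\operatorname{Re}\hat R_l(y)}{1/g-\operatorname{Re}\hat\chi_l(y)}\,dy.$$

The low modes contribute $2\lambda c_N+o(1)$.

For $\omega=0$ and $|n|>N$, Lemma 5.2 gives

$$\frac{R(p)}{s(p)}=\frac b{a|y|^2}+\frac1{|y|^2}\Big(\frac{\hat R_0(y)}{\hat a(y)}-\frac ba\Big)+O\Big(\frac{\log\mu}{\mu|y|^4}\Big).$$

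The error term contributes $O(N^{-2}\log\mu)$. The middle term is continuous for $y\neq0$ and is $O(1/|y|)$, so its Riemann sums converge. The first term, together with the low modes, contributes

$$2\lambda\sum_{|n|\le\kappa\ell\sqrt\mu/2\pi}\frac1{1+4\pi^2|n|^2}+o(1)=\frac\lambda{2\pi}\log\mu+\text{const}+o(1).$$

None of these limits depends on $t$. Subtracting (5.3) proves the claim. $\square$

### 5.6. Conclusion of the proof

Let $\mathcal G$ be the event of Lemma 5.5, and write $V=V_{N,\theta_\mu}$. Then

$$\mathbb E\big|F_z\big(e^{-E_\mu}\mathcal D-e^{-V}\big)\big|\lesssim\mu^{-c}\,\mathbb E|F_ze^{-V}|+\mathbb E\Big[\mathbf 1_{\mathcal G^c}|F_z|\big(e^{|E_\mu|}|\mathcal D|+e^{-V}\big)\Big].$$

The variable $F_z$ is bounded in every $L^\gamma$. So is $e^{-V}$, by Lemma 5.6 and Proposition 3.2. The first term therefore tends to zero. By Hölder's inequality and Lemma 5.4, the second is at most $\exp((\log\mu)^C-c\mu^c)$.

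With (5.7), this shows that

$$\frac{\mathcal Z(z)}{\mathcal Ne^{E_\mu}}-\mathbb E[F_ze^{-V}]\to0,$$

uniformly on the unit polydisc. Both terms are entire in $z$, so their derivatives at $0$ also differ by $o(1)$. Jensen's inequality gives $\mathbb Ee^{-V}\ge1$. Proposition 3.1 now follows from Lemma 5.1. $\square$

## Appendix A. Gaussian estimates

We use three published inequalities. None of the constants depends on the dimension.

**(A1) Hypercontractivity** [16, Chapters 5 and 6]. If $X$ is a polynomial of degree at most $k$ in jointly Gaussian variables, then $\mathbb P(|X|>x\,\mathbb E|X|)\le C_k\exp(-c_kx^{2/k})$.

**(A2) Isoperimetry** [3]. Let $\xi\in\mathbb C^n$ have density $\pi^{-n}e^{-|\xi|^2}$. If a closed set $\mathcal A$ has probability at least $\frac12$, then $\mathbb P(\operatorname{dist}(\xi,\mathcal A)>x)\le e^{-x^2}$ for $x\ge0$.

**(A3) Noncommutative Khintchine inequality** [5]. For a matrix $A$ with centred jointly Gaussian entries and an integer $k\ge1$,

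$$\mathbb E\|A\|_{2k}^{2k}\le C_k\big(\operatorname{tr}(\mathbb EA^*A)^k+\operatorname{tr}(\mathbb EAA^*)^k\big).$$

## Appendix B. Basic estimates for the propagator

Here we prove Lemma 5.2. We write $\int de$ for the normalized average over the unit circle.

Let $\Psi$ be smooth on $\mathbb R\times\{|v|<2\}$ and vanish for $|\varepsilon|\ge C$. The function $k\mapsto\Psi(\varepsilon_k,k/\sqrt\mu)$ has support of bounded area, and its fourth derivatives are $O(\mu^2\|\Psi\|_{C^4})$. Since $L=\ell\mu$, Poisson summation gives

$$\frac1{L^2}\sum_k\Psi\Big(\varepsilon_k,\frac k{\sqrt\mu}\Big)=\frac1{4\pi}\int d\varepsilon\int de\,\Psi\big(\varepsilon,\sqrt{1+\varepsilon/\mu}\;e\big)+O(\mu^{-2}\|\Psi\|_{C^4}).\tag{B.1}$$

Dropping the square root costs $O(\mu^{-1}\|\Psi\|_{C^1})$. We apply (B.1) using

$$\varepsilon_{k-q}=\varepsilon_k-2(k/\sqrt\mu)\cdot y+|y|^2/\mu.$$

The propagator satisfies

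$$|\partial_\varepsilon^jG_\delta|\lesssim_j\langle\omega\rangle^{-1},\qquad\overline{G_\delta(\varepsilon,\omega)}=G_\delta(\varepsilon,-\omega)=-G_\delta(-\varepsilon,\omega).$$

For $|\omega|\le\pi/\delta$, the functions $G_\delta$ and $\partial_\varepsilon G_\delta$ differ from $\mathsf G$ and $\partial_\varepsilon\mathsf G$ by $O(\delta)$. Replacing $\beta$ by $\beta_c$, at fixed frequency index, changes the latter by $O(\langle\omega\rangle^{-1}\mu^{-1}\log\mu)$.

*Proof of (i).* The bound on $\chi^\sharp$ follows from

$$\sum_{\omega'}\langle\omega'\rangle^{-1}\langle\omega'-\omega\rangle^{-1}\lesssim\langle\omega\rangle^{-1}\log(1+\langle\omega\rangle).$$

By (B.1), up to $\mu^{-1}$ times this quantity, $\chi(p)$ equals

$$\frac1{4\pi\beta}\sum_{\omega'}\int d\varepsilon\int de\;G_\delta(\varepsilon,\omega')\,\overline{G_\delta(\varepsilon-2e\cdot y,\omega'-\omega)}.\tag{B.2}$$

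The substitution $(\varepsilon,e)\mapsto(-\varepsilon,-e)$ shows that (B.2) is real. The substitution $\omega'\mapsto-\omega'$ gives $\overline{\chi(\omega,q)}=\chi(-\omega,q)$, and likewise for $R$. This proves reality at $\omega=0$.

*Proof of (ii) and (iii).* The formula for $\chi(0)$ follows from (B.1) and $\beta^{-1}\sum_\omega(\varepsilon^2+\omega^2)^{-1}=\tanh(\beta\varepsilon/2)/(2\varepsilon)$. Next,

$$\chi(0)-\chi^\sharp(p)=\frac1{2\Omega}\sum_K\big(|G(K)|-|G(K-p)|\big)^2,\qquad\chi(0)-\operatorname{Re}\chi(p)=\frac1{2\Omega}\sum_K|G(K)-G(K-p)|^2.$$

Let $\omega\ne0$. The upper bound in (ii) is then immediate. For the lower bound, keep in the first sum only a frequency $\omega'=\pm\pi/\beta$ for which $\omega'-\omega$ has distance at least $3\pi/\beta$ from $2\pi\mathbb Z/\delta$. The modulus $|G_\delta|$ decreases in $|\omega|$ on $[0,\pi/\delta]$. By (B.1), the $\ell^2$ norms in $k$ of $G$ at these two frequencies therefore differ by at least $cL$. The triangle inequality gives the lower bound.

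Let $\omega=0$. For smooth compactly supported $h$, write $h(\varepsilon_k)-h(\varepsilon_{k-q})$ as an integral of $h'$. After division by $|y|$ it has the form $\Psi(\varepsilon_k,k/\sqrt\mu)$, with $\|\Psi\|_{C^4}\lesssim\|h\|_{C^5}$. So (B.1) gives

$$\frac1{L^2}\sum_k|h(\varepsilon_k)-h(\varepsilon_{k-q})|^2=|y|^2\big(I_h(y)+O(\mu^{-1}\|h\|_{C^5}^2)\big),$$

$$I_h(y)=\frac1{4\pi|y|^2}\int d\varepsilon\int de\,|h(\varepsilon)-h(\varepsilon-2e\cdot y)|^2.$$

The function $I_h$ is Lipschitz, with $I_h(0)=\frac1{2\pi}\int|h'|^2$. It is strictly positive if $h\ne0$.

Taking $h=G_\delta(\cdot,\omega')$ and summing over $\omega'$ proves (iii), with $\hat a=\frac{T_c}2\sum_{\omega'}I_{\mathsf G(\cdot,\omega')}$. It also proves the upper bound in (ii). For the lower bound take $h=|G_\delta(\cdot,\pi/\beta)|$, which converges in $C^5$ to the nonzero function $|\mathsf G(\cdot,\pi T_c)|$.

*Proof of (iv).* Define $\hat\chi_l$ by (B.2) with $\mathsf G$ and $\beta_c$ in place of $G_\delta$ and $\beta$. Define $\hat R_l$ in the same way, with the extra factor $|\mathsf G(\varepsilon,\omega')|^2$. The stated approximations follow from (B.1) and the properties of $G_\delta$ above.

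Finally, $2\operatorname{Re}R(\omega,q)=R(\omega,q)+R(-\omega,q)$. The identity $\coth x+\coth x'=\sinh(x+x')/(\sinh x\sinh x')$ gives

$$|G_\delta(\varepsilon,\omega'-\omega)+G_\delta(\varepsilon,\omega'+\omega)|\lesssim\frac{\langle\omega'\rangle}{\langle\omega'-\omega\rangle\langle\omega'+\omega\rangle}.$$

Hence

$$|\operatorname{Re}R(p)|\lesssim\sum_{\omega'}\langle\omega'\rangle^{-2}\langle\omega'-\omega\rangle^{-1}\langle\omega'+\omega\rangle^{-1}\lesssim\langle\omega\rangle^{-2}.\qquad\square$$
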